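\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\PP{{\mathbf P}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\m{{\mathfrak m}}
\def\s{{\mathfrak s}}
\def\p{{\mathfrak p}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Lie{\mathrm{Lie}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Centers of $\ell$-adic and Mumford--Tate groups]
{Centers of $\ell$-adic monodromy groups and Mumford--Tate groups
of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

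\begin{document}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a finitely generated field $F$, and let
$\ell$ be a prime different from the characteristic. Write $G_\ell$ for the
identity component of the Zariski closure of the Galois image in
$GL(V_\ell(A))$, and $\mu_A$ for the group of roots of unity in the center of
$\End^0(A)$. Silverberg and Zarhin \cite{SZ} showed, for $F$ global or of
characteristic zero, that $\mu_A\cap G_\ell(\Q_\ell)$ is the same for all
$\ell$. When $F\subset\C$, the Mumford--Tate conjecture predicts that this
group is $\mu_A\cap MT_A(\Q)$, and their theorem leaves the prediction open.
In \S\ref{centers} we prove the stronger equality of centers
\begin{equation}\label{main}
Z(G_\ell)=Z(MT_A)\times_\Q\Q_\ell
\end{equation}
for every $A$ without geometrically simple factors of type IV. There is no
hypothesis on the dimension or the reduction of $A$, and the Mumford--Tate
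conjecture is not assumed. We also prove \eqref{main} in the presence of
type IV, unless $MT_A$ has a special unitary factor from one of two explicit
families (Definition \ref{exc}). The smallest of these is $SU(4,6)$. For all
$A$, and in every characteristic, we show that the whole of $Z(G_\ell)$ is
independent of $\ell$.

We fall short of proving \eqref{main} for the two families. For them we bound
the exponent of the finite discrepancy, and we show that the general validity
of \eqref{main} is equivalent to the Mumford--Tate conjecture for these
factors (Proposition \ref{rest}).

Vasiu (Theorem 1.3.1 of \cite{Vasiu}) and Ullmo and Yafaev \cite{UY} proved
that the two sides of \eqref{main} have the same identity component. This does
not determine the roots of unity that they contain, since the groups of
components depend on the semisimple parts. Pink's work \cite{Pink} restricts
the simple factors of $G_\ell$, but it allows several of them to lie in one
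simple factor of $MT_A$ through a tensor product, as
$\mathfrak{sl}_2^3$ lies in $\mathfrak{sp}_8$. Such tensor products could make
the center of $G_\ell$ too small, and most of our work goes into excluding
them.

This is done in \S\ref{hecke}. One of the factors gives a Zariski dense set of
Hecke translates of small height on a Shimura variety. Another gives an
endomorphism of the reduction at a place $v$, which survives on all these
translates at all places above $v$. An interpolation determinant then violates
the product formula. Such determinants go back to Laurent \cite{Laurent}, and
we estimate ours $v$-adically, as Heath-Brown does in \cite{HB}. Our zero
estimate combines the usual chain of zero loci (see \cite{Philippon}) with the
use of monodromy and Hecke operators introduced by Edixhoven and Yafaev
\cite{EY}. In \S\ref{centers} we use Serre's Frobenius tori \cite{Serre}, the
Galois conjugates of Hodge--Tate cocharacters as in \cite{Pink}, and
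Deligne's auxiliary abelian varieties \cite{Corvallis}. Commelin
\cite{Commelin}, following Vasiu, combined these varieties with Faltings'
theorem to treat products of abelian varieties that satisfy the Mumford--Tate
conjecture. Lemma \ref{distinct} adapts that idea.

\section{Definitions, notation, and lemmas}
\label{notation}

We write $\End^0(A)$ for the algebra of geometric endomorphisms tensored with
$\Q$, and $Z(G)$ for the center of $G$. The group $G_\ell$ is unchanged by
finitely generated extensions of $F$, which we make freely. Its derived Lie
algebra is denoted by $\g_\ell$.

If $F\subset\C$, put $V=H_1(A(\C),\Q)$, so that
$V_\ell(A)=V\otimes\Q_\ell$. Let $\m$ be the derived Lie algebra of the
Mumford--Tate group $MT_A\subset GL(V)$. The projector of $V\otimes\C$ onto
$H^{-1,0}$ lies in $\Lie(MT_A)\otimes\C$. Let $\eta$ be its component in
$\m\otimes\C$. Then $\bar\eta=-\eta$, the eigenvalues of $\ad\eta$ lie in
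$\{0,\pm1\}$, and $\exp(\pi i\ad\eta)$ is a Cartan involution of
$\m\otimes\R$. The component of $\eta$ in each $\Q$-simple ideal of $\m$ is
nonzero.

\begin{defn}\label{exc}
A $\Q$-simple ideal of $\m$ is {\em exceptional} if all its noncompact real
simple factors are isomorphic to one and the same algebra among
$$\mathfrak{su}\Bigl(\tbinom{m-1}{k-1},\tbinom{m-1}{k}\Bigr)
\quad(2\le k<m/2),\qquad
\mathfrak{su}(2^{2e-1},2^{2e-1})\quad(e\ge2).$$
Its geometric simple factors are then isomorphic to $\mathfrak{sl}_n$, with
$n=\binom mk$ or $n=4^e$. We call them exceptional as well, and call $n$ their
{\em size}.
\end{defn}

\begin{thm}\label{known}
Suppose $A$ is an abelian variety over a finitely generated field $F$.
\begin{enumerate}
\item[(i)] $G_\ell$ is reductive, and its commutant in $\End(V_\ell(A))$ is
$\End^0(A)\otimes\Q_\ell$.
\item[(ii)] If $F\subset\C$, then $G_\ell\subseteq MT_A\times\Q_\ell$, and
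the centers of these groups have the same identity component.
\item[(iii)] If $F$ is a large enough number field, then a set of places $v$
of density one has the following property. The reduction $A_v$ is good, the
algebraic subgroup $T$ of $\Q[\pi]^\times$ generated by its Frobenius $\pi$ is
a torus, and $T\times\Q_\ell$ is a maximal torus of $G_\ell$ for all $\ell$
prime to $v$.
\end{enumerate}
\end{thm}

\begin{proof}
For (i) see \cite{Faltings}, \cite{FW}, \cite{Zarhin}, and Chapter XII of
\cite{MB}. For (ii) see \cite{Deligne}, \cite{Vasiu}, and \cite{UY}. For (iii)
see \cite{Serre} or \S3 of \cite{Pink}. In (iii), $\pi$ acts on $V_\ell(A)$
through the choice of a place of $\bar F$ above $v$.
\end{proof}

In particular, if $F\subset\C$ then $G_\ell$ and $MT_A\times\Q_\ell$ have the
same commutant, and the left side of \eqref{main} is contained in the right
side.

\begin{lem}\label{special}
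Suppose $F\subset\C$, and fix $\ell$. Then $A$ has a specialization over a
number field with the same groups $G_\ell$ and $MT_A$.
\end{lem}

\begin{proof}
Spread $A$ out over a smooth variety over a number field. By \cite{Serre},
some closed fiber has the same $G_\ell$. This group contains a subgroup of
finite index of the geometric monodromy group, and by Theorem \ref{known}(ii)
so do the Mumford--Tate groups of both fibers. A Hodge tensor on either fiber
therefore has a finite monodromy orbit. By the theorem of the fixed part it is
a Hodge tensor on the other.
\end{proof}

\begin{lem}[see \S3 of \cite{HT}, 1.3 of \cite{Corvallis}, or \S4 of
\cite{Pink}]\label{list}
Suppose $\s$ is a simple Lie algebra over an algebraically closed field of
characteristic zero, $U$ is an irreducible module, and a semisimple element
$\theta\in\s$ has exactly two eigenvalues on $U$. Then one of the following
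holds.
\begin{enumerate}
\item[(a)] $\s=\mathfrak{sl}(U)$.
\item[(b)] $\s=\mathfrak{sl}_m$, $U$ is the $k$-th exterior power of the
standard module with $2\le k\le m-2$, and the eigenvalues of $\theta$ on the
standard module have multiplicities $1$ and $m-1$.
\item[(c)] $U$ is the spin module of type $B$ or the standard module of type
$C$.
\item[(d)] $\s$ is of type $D_n$ with $n\ge4$, $U$ is the vector module or a
half-spin module, and the two eigenvalues have equal multiplicity. On at least
one of these three modules $\theta$ has more than two eigenvalues.
\end{enumerate}
\end{lem}

These modules are minuscule. So the center of the simply connected group acts
on distinct ones through distinct nontrivial characters.

Since $\m\otimes\R$ has a compact Cartan subalgebra, $\m$ splits over a Galois
CM field $E\subset\C$. Complex conjugation preserves each simple ideal of
$\m\otimes E$ and carries each irreducible module to its dual. If $U$ is an
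$\m\otimes E$-module and $\sigma:E\to\C$ is an embedding, put
$U_\sigma=U\otimes_{E,\sigma}\C$.

\begin{defn}
An irreducible $\m\otimes E$-module $U$ is {\em admissible} if exactly one
simple ideal acts nontrivially on it, and $\eta$ has at most two eigenvalues
on each $U_\sigma$.
\end{defn}

By Lemma \ref{list} there are finitely many admissible modules. They include
their own duals and the standard module of every ideal $\mathfrak{sl}_n$.
Every irreducible $\m\otimes E$-submodule of $V\otimes E$ is a tensor product
of admissible modules.

Fix a CM type of $E$. If $U$ is admissible and $\eta$ is nonzero on
$U_\sigma$, write its eigenvalues as $-a_U(\sigma)$ and $1-a_U(\sigma)$. If
$\eta$ is zero on $U_\sigma$, let $a_U(\sigma)$ be $1$ or $0$ according as
$\sigma$ is in the CM type or not.

\begin{lem}[compare 2.3.10 of \cite{Corvallis}]\label{aux}
Every admissible $U$ is $H_1(A_U,\Q)$ for a complex abelian variety $A_U$
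with multiplication by $E$, whose Hodge projector on $U_\sigma$ is
$\eta+a_U(\sigma)$. Let $A^+=A\times\prod_UA_U$. Then the derived Lie algebra
of $MT_{A^+}$ is $\m$. The center of $\Lie(MT_{A^+})$ acts on $U$ through a
map to $E$ that depends only on the function $a_U$.
\end{lem}

\begin{proof}
We have $a_U(\sigma)+a_U(\bar\sigma)=1$, so the projector defines a Hodge
structure of type $\{(-1,0),(0,-1)\}$ on the $\Q$-space $U$. There is an
$\m$-invariant $E$-Hermitian form on $U$. Because $\exp(\pi i\ad\eta)$ is a
Cartan involution, the form is definite on each eigenspace of $\eta$ in
$U_\sigma$, with opposite signs if there are two. Multiplying by a totally
imaginary element with suitable signs and taking the trace gives a
polarization.

Let $\Lie(MT_A)$ act on each $U$ through its projection to $\m$. For each
function $a$ that occurs, let a copy of $E$ act by scalars on all $U$ with
$a_U=a$. The algebraic Lie algebra $\Lie(MT_A)\oplus\bigoplus_aE$ contains
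the Hodge projector of $A^+$ after tensoring with $\C$. Hence it contains
$\Lie(MT_{A^+})$, which maps onto $\Lie(MT_A)$. The remaining assertions
follow.
\end{proof}

\section{Hecke translates}
\label{hecke}

Suppose $F\subset\C$ is a number field, $p$ is a prime, and $A$ has good
reduction at a place $v$ of residue characteristic $q\ne p$. Suppose $L$ is a
totally real number field and $\p$ is a prime of $L$ with $L_\p=\Q_p$. After
choosing a place of $\bar F$ above $v$, we let $\End^0(A_v)\otimes L$ act on
$V_p(A)$ through $L\to L_\p$. Suppose $\h$ is an absolutely simple ideal of
$\m\otimes L$ such that $\h_\p=\h\otimes_LL_\p\subset\End(V_p(A))$ is split.

\begin{thm}\label{key}
If $\xi\in\End^0(A_v)\otimes L$ commutes on $V_p(A)$ with all the
$\Gal(\bar F/F)$-conjugates of some nonzero nilpotent $N\in\h_\p$, then $\xi$
commutes with $\h_\p$.
\end{thm}

The proof occupies this section. Assume that $\xi$ does not commute with
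$\h_\p$. The letters $c$ and $C$ denote positive constants, which may change
from line to line and depend only on the data fixed before Lemma \ref{few}.

Let $x$ denote the Hodge structure on $W=V\otimes L$, polarized by the trace
of a polarization of $V$. A self-dual lattice in $W$ gives a principally
polarized abelian variety $B$ isogenous to a power of $A$. Give it a level
$n_0$ structure, with $n_0\ge3$ prime to $pq$. We may assume that all this is
defined over $F$, that $\dim B\ge2$, and, after multiplying by an integer,
that $\xi$ is an endomorphism of $B_v$. Put $\Lambda=T_p(B)\subset
W_p=W\otimes\Q_p$. The algebra $\h_\p$ acts on the summand of $W_p$ belonging
to $\p$, and by zero on the others.

Let $O$ be the ring of integers of the completed maximal unramified extension
of $F_v$. Let $\varpi$ be a uniformizer, $\mathbf F$ the residue field, and
$\bar O$ the integral closure of $O$ in an algebraic closure, with
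$\ord\varpi=1$. Each $F$-embedding $\iota:\bar F\to\bar O[1/q]$ turns $\xi$
into an operator $\xi_\iota\in\End(\Lambda)$. These operators are Galois
conjugates of one another, so each of them commutes with $N$.

Let $S$ be the moduli scheme over $\Z[1/pn_0]$ of principally polarized
abelian varieties of dimension $\dim B$ with level $n_0$ structure. Embed its
minimal compactification $S^*$ in a projective space $\PP$ by a power $\cL$ of
the Hodge line bundle. The self-dual lattices in $V_p$ within a given distance
of the Tate module form a finite \'etale cover $S'\to S$, and passing to the
isogenous variety gives a second map $S'\to S$. Both maps extend to finite
maps from the minimal compactification of $S'$ to $S^*$, and the two pullbacks
of $\cL$ are identified by the isogeny (see V.2 and VII.3 of \cite{FC}).

Let $H$ be the simply connected $L$-group with Lie algebra $\h$, and put
$\cG=H(L_\p)$. The orbit $\mathcal D=H(L\otimes\R)x$ is a Hermitian symmetric
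subdomain of Siegel space, of dimension $d\ge1$. Choose a compact open
subgroup $K^\p K$ of the finite adelic points of $H$ that preserves the
lattice and the level structure. We take $K\subset\cG$ to be a pro-$p$ group,
and $K^\p$ so small that $\Gamma=H(L)\cap K^\p$ is torsion-free. For open
$J\subseteq K$, strong approximation gives
$$Y_J:=\Gamma\backslash(\mathcal D\times\cG/J)
=(\Gamma\cap J)\backslash\mathcal D.$$
These are smooth irreducible varieties, finite and unramified over $S_\C$. The
group $\cG$ acts on the right on $Y_\infty=\varprojlim Y_J$. Put $Y=Y_K$ and
$\tilde x=[x,1]\in Y_\infty$. An element of $\Gamma$ that fixes $x$ commutes
with $\m\otimes L$, so it is central and hence trivial. Thus $g\mapsto[x,g]$
is injective from $\cG/J$ to $Y_J$.

For $t\in\Q_p$ put $u(t)=\exp(tN)\in\cG$ and $\Lambda_t=u(t)\Lambda$. The
point $y_t=[x,u(t)]\in Y$ maps to the point $x_t\in S(\bar F)$ given by the
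variety $B_t$ isogenous to $B$ with Tate module $\Lambda_t$. Since
$\xi_\iota$ preserves $\Lambda_t$, {\em the element $\xi$ is an endomorphism
of the reduction of $B_t$, for every $t$ and every $\iota$.}

\begin{lem}\label{stab}
Suppose $X\subsetneq Y_\infty$ is an irreducible closed subset of positive
dimension that meets $\tilde x\cG$. Then its stabilizer in $\cG$ is compact
and open.
\end{lem}

\begin{proof}
We may assume $\tilde x\in X$. Let $X_K$ be the image of $X$ in $Y$, and let
$\Pi\subseteq\Gamma\cap K$ be the monodromy group of a resolution of $X_K$,
based at a point above $y_0$. It is infinite, because the period map is not
constant. By Theorem 1 of \cite{Andre}, the identity component of its Zariski
closure in $GL(W)$ is normalized by the generic Mumford--Tate group, and hence
by $MT_A$. Its Lie algebra is therefore a nonzero $\m$-stable $\Q$-subspace of
$\h$, and so spans $\h$ over $L$. Thus $\Pi$ is Zariski dense in $H$. The Lie
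algebra of its closure in $\cG$ is then a nonzero ideal of the simple
$\Q_p$-algebra $\h_\p$, so this closure is open.

Now $X$ is a component of the preimage of $X_K$. These components are permuted
transitively by $K$, and one is stabilized by the closure of $\Pi$. So the
stabilizer of $X$ is open. By a theorem of Tits (see \cite{Prasad}), an open
subgroup of $\cG$ is either compact or all of $\cG$. In the second case $X_K$
contains the image of $\Gamma x$. By strong approximation with respect to
$\p$, the group $\Gamma$ is dense in $H(L\otimes\R)$. This gives $X_K=Y$, a
contradiction.
\end{proof}

Let $Y_J^*$ be the normalization of $S^*_\C$ in $Y_J$. We compute degrees on
it with the ample bundle $\cL$.

\begin{lem}\label{zero}
If a nonzero section of $\cL^D$ on $Y_J^*$ vanishes at $[x,u(t)]$ for all
$t\in p^{-n}\Z_p$, then $n\le C\log(2D[K:J])$.
\end{lem}

\begin{proof}
Taking the norm, we may assume $J=K$. Call the section $f$.

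If a closed set $X\subseteq Y_\infty$ is stable under an open subgroup
$J'\subseteq K$, let $\nu(X)$ be $\vol(J')$ times the sum of the degrees of
the components of $X/J'$. This is independent of $J'$ and invariant under
$\cG$. We claim that
\begin{equation}\label{volume}
\nu(X\Omega)\ge c\vol(\Omega)
\end{equation}
for every irreducible closed $X\ne Y_\infty$ meeting $\tilde x\cG$ and every
compact open set $\Omega\subset\cG$. If $X$ is a point, then
$\nu(X\Omega)=\vol(\Omega)$. Otherwise its stabilizer $\Sigma$ is compact and
open. There are finitely many conjugacy classes of maximal compact subgroups
in $\cG$, so some conjugate of $\Sigma$ meets $K$ in a subgroup of bounded
index in that conjugate. Since degrees are positive integers,
$\nu(X)\ge c\vol(\Sigma)$. As $X\Omega$ consists of
$\vol(\Sigma\Omega)/\vol(\Sigma)$ distinct translates of $X$, the claim
follows.

For $0\le r\le n$ put
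$$X_r=\{y\in Y_\infty: f(yu(t))=0\text{ for all }t\in p^{-r}\Z_p\}.$$
This set contains $\tilde x$. It is stable under $u(p^{-r}\Z_p)$ and under
$J_r=\bigcap_{t\in p^{-r}\Z_p}u(t)Ku(-t)$. Since $\mathrm{Ad}\,u(t)$ is
polynomial in $t$, we have $\vol(J_r)\ge cp^{-Cr}$. B\'ezout's inequality on
$Y^*_{J_r}$ gives $\nu(X_r)\le D^d\nu(Y_\infty)$.

Let $d_r$ be the largest dimension of a component of $X_r$ that meets
$\tilde x\cG$. The $d_r$ are nonincreasing and lie in $[0,d-1]$. Suppose
$r\le r'\le n$ and $d_r=d_{r'}$. Take a component $X$ of $X_{r'}$ of this
dimension that meets $\tilde x\cG$, and put $\Omega=u(p^{-r'}\Z_p)J_r$. Each
$Xg$ with $g\in\Omega$ lies in $X_r$ and meets $\tilde x\cG$, so it is a
component of $X_r$. Since $\vol(\Omega)\ge cp^{r'-Cr}$, inequality
\eqref{volume} gives $r'\le C(r+\log2D)$. Applying this on each of the at most
$d$ intervals where $d_r$ is constant proves the lemma.
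\end{proof}

In particular the $x_t$ are Zariski dense in the image of $Y$, which is
therefore defined over $\bar F$. The $Y_J$ are finite \'etale over the
normalization of this image, so they too descend to $\bar F$. We enlarge $F$
so that $Y\to S$ is defined over $F$. Since $\mathrm{Ad}(K)$ is open in
$\mathrm{Aut}(\h_\p)$, we may also assume that each element of
$\Gal(\bar F/F)$ acts on $W_p$ as $\rho\kappa_0$, where $\kappa_0\in K$ and
$\rho\in GL(\Lambda)$ commutes with $\cG$.

Let $m$ be a large integer and put $s=p^{-m}$. Let $\mathcal F=K\Lambda_s$, a
finite set of lattices, and let $I\le p^{Cm}$ be its cardinality.

\begin{lem}\label{few}
There is an $\epsilon>0$ such that, for all $m$ and $\iota$, the operator
$\xi_\iota$ preserves at most $CIp^{-\epsilon m}$ members of $\mathcal F$.
\end{lem}

\begin{proof}
Fix one of the $\xi_\iota$ and call it $\xi_0$. Put $\partial=\ad N$, and let
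$b$ be the largest integer such that $\partial^b$ is nonzero on the span of
the $\cG$-conjugates of $\xi_0$. This span is a nontrivial module over the
simple algebra $\h_\p$, so $b\ge1$.

Write $\xi_\iota=\rho\kappa_0\xi_0\kappa_0^{-1}\rho^{-1}$ as above. Suppose
$\xi_\iota$ preserves $\kappa\Lambda_s$, and put
$\zeta=\kappa^{-1}\xi_\iota\kappa$. Then $\zeta$ and $e^{-s\partial}\zeta$
both lie in $\End(\Lambda)$, and $\partial^{b+1}\zeta=0$. Applying
$\partial^{b-1}$ to their difference gives
$\|\partial^b\zeta\|\le Cp^{-m}$, for the operator norm attached to $\Lambda$.
Thus $\|\phi(\kappa_0^{-1}\kappa)\|\le Cp^{-m}$, where
$\phi(g)=\partial^b(g^{-1}\xi_0g)$. The map $\phi$ is regular and nonzero on
$H\times L_\p$, so it vanishes on no open subset of $K$. By Weierstrass
preparation, the subset of $K$ where $\|\phi\|\le\delta$ has measure at most
$C\delta^\epsilon$, for some $\epsilon>0$.
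\end{proof}

Let $Y_s=Y_J$, where $J$ is the stabilizer of $\Lambda_s$ in $K$. It is a
connected component of $Y\times_SS'$ for a suitable $S'$, and its fiber over
$y_t$ is the set of lattices $u(t)\mathcal F$. The two maps $S'\to S$ give a
finite map $Y_s^*\to\PP\times\PP$, which sends $[x,u(t)]$ to $(x_t,x_{t+s})$.

\begin{lem}\label{local}
Fix $c_0>0$, and suppose $m$ is large enough. Suppose $f_1,\dots,f_R$ are
monomials of bidegree $(k,k)$ on $\PP\times\PP$, with $k\ge1$ and
$R\ge c_0Ik^d$, and suppose $t_1,\dots,t_R\in\Q_p$. Then for every $\iota$,
if the points are given coordinates that generate the unit ideal of $\bar O$,
$$\ord\det\bigl(f_i(\iota x_{t_j},\iota x_{t_j+s})\bigr)
\ge cRk\,p^{\epsilon m/2d}.$$
\end{lem}

\begin{proof}
We first build a model of $Y$ that depends on neither $m$ nor $\iota$. The
endomorphisms $\xi'$ of the universal abelian scheme with
$\mathrm{Tr}(\xi'\xi'^\dagger)=\mathrm{Tr}(\xi\xi^\dagger)$, where $\dagger$
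is the Rosati involution, form a scheme $\mathcal Z$ that is finite and
unramified over $S_{\mathbf F}$. Over the henselization of $S_O$ at an
$\mathbf F$-point, $\mathcal Z$ is a disjoint union of closed subschemes.
Their ideals $\mathcal J_z$ contain $\varpi$ and are indexed by the points $z$
of the fiber. The product of the $\mathcal J_z$ is the zeroth Fitting ideal of
$\mathcal O_{\mathcal Z}$.

On the normalization of $S^*_O$ in $Y$, blow up a coherent extension of this
Fitting ideal, and also the ideal of the boundary. Then apply Theorem 6.5 of
\cite{dJ}. We obtain a finite extension $O'\subset\bar O$ of $O$, of degree
$e$, and an integral regular projective $O'$-scheme $\cX$ of relative
dimension $d$. It maps to $S^*$, and its generic fiber maps onto $Y^*$. Its
special fiber is reduced, and together with the divisor lying over the
boundary it has strict normal crossings. Let $\cU\subseteq\cX$ be the preimage
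of $S$. On the henselizations of $\cU$ the product of the $\mathcal J_z$ is
invertible, and hence so is each $\mathcal J_z$.

Now fix $m$ and $\iota$. Since $B$ has good reduction and $S'\to S$ is finite
\'etale, $\iota x_t\in S(O)$. Lift each $\iota y_t$ to a point
$w_t\in\cU(\bar O)$. In particular the special fiber of $\cU$ is nonempty, so
every connected finite \'etale cover of $\cU$ has an $O'$-point, and therefore
a geometrically connected generic fiber. It follows that the pullback of
$\iota Y_s$ extends to an open and closed subscheme $\cU_s$ of
$\cU\times_SS'$. This cover of $\cU$ has degree $I$, and its monodromy group
is a $p$-group. Let $w_t'\in\cU_s(\bar O)$ be the point above $w_t$ given by
$\Lambda_{t+s}$.

Let $\psi:\cX_s\to\cX$ be the normalization of $\cX$ in $\cU_s$. The $f_i$
are sections of $\psi^*\cL^{2k}$. Let $P$ be a component of the special fiber
of $\cX$ that meets $\cU$. By Abhyankar's lemma (XIII.5 of \cite{SGA}), $\psi$
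is \'etale locally a disjoint union of quotients of covers obtained by
extracting $p$-power roots of the equations of the boundary. So $\psi^{-1}(P)$
is a {\em disjoint} union of integral schemes $P'$. Each $P'$ is thus a
Cartier divisor whose normal bundle is the pullback of that of $P$.

Next we show that the points $w'_t$ are close to few of the $P'$. The
reduction of $B_t$, together with $\xi$, is a point $z$ of $\mathcal Z$. In
the henselization $\mathcal R$ of $\cX$ at the reduction of $w_t$, the ideal
$\mathcal J_z$ is generated by a divisor of $\varpi$. Write this generator as
$\prod\tau_i^{a_i}$, where the $\tau_i$ are the equations of at most $d+1$
components of the special fiber, and $0\le a_i\le e$. At the $O$-point
$\iota x_t$ the ideal $\mathcal J_z$ generates $\varpi O$, so
$\sum a_i\ord\tau_i(w_t)=1$. Choose $i$ with
\begin{equation}\label{close}
a_i>0\quad\text{and}\quad\ord\tau_i(w_t)\ge c_1:=1/(e(d+1)).
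\end{equation}
Let $P_t$ be the component defined by $\tau_i$. Let $P'_t$ be the component
above it that contains the reduction of $w'_t$. Call the components $P'_t$,
for $t\in\Q_p$, {\em marked}. We claim that
\begin{equation}\label{marked}
\sum_{P'\text{ marked}}\deg(P'\to\psi(P'))\le CIp^{-\epsilon m}.
\end{equation}

Fix $P$ and a geometric generic point of it. The fiber of $\cU_s$ there is a
set of $I$ lattices, and the fiber of $\mathcal Z$ is a set of at most $C$
endomorphisms. Call such an endomorphism thin if the number of these lattices
that it preserves obeys the bound of Lemma \ref{few}. The lattices preserved
by some thin endomorphism form a monodromy-stable set of size at most
$CIp^{-\epsilon m}$. Suppose $P_t=P$. Since $a_i>0$, the endomorphism $\xi$
extends over $\mathcal R/\tau_i$. Specialization through this ring identifies
the generic rational Tate module with $W_p$, the set of lattices with
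$u(t)\mathcal F$, and the extended endomorphism with $\xi_\iota$. As
$\xi_\iota$ commutes with $u(t)$, it is thin. It preserves $\Lambda_{t+s}$,
which is a point of $P'_t$. This proves \eqref{marked}.

On each $P$ fix a very ample bundle $\mathcal H$ such that
$\mathcal H\otimes\cL^{-2}$ and $\mathcal H\otimes\mathcal O(P)|_P$ have
nonzero sections. An ample and globally generated line bundle on an integral
projective variety of dimension $d$ has at most $\deg+d$ independent sections.
Hence, for $j\ge0$,
$$h^0\bigl(P',\psi^*\cL^{2k}(-jP')|_{P'}\bigr)
\le h^0(P',\psi^*\mathcal H^{k+j})\le C\deg(P'\to P)(k+j)^d.$$
Put $n=\lfloor kp^{\epsilon m/2d}\rfloor$. Let $\mathcal E\subseteq O'^R$ be
the module of linear combinations of the $f_i$ that vanish to order at least
$n$ along every marked component. Filtering by the order of vanishing and
using \eqref{marked}, we find that its colength $\lambda$ satisfies
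$$\lambda\le Cn(k+n)^dIp^{-\epsilon m}\le Cc_0^{-1}nRp^{-\epsilon m/2}.$$
By \eqref{close}, every element of $\mathcal E$ has valuation at least $c_1n$
at every $w'_t$. Replacing the $f_i$ by a basis of $\mathcal E$ raises the
valuation of the determinant by $\lambda/e$. So the original determinant has
valuation at least $c_1nR-\lambda$, and this is at least $c_1nR/2$ for large
$m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The image of $Y_s^*$ in $\PP\times\PP$ is irreducible of dimension $d$. Let
$\delta\le CI$ be its degree in the Segre embedding. Its fiber over $x_0$ is a
finite linear section. The points $[x,\kappa u(s)]\in Y$ with $\kappa\in K$
are at least $I$ in number, and $Y\to S$ has bounded fibers. So this section
has at least $cI$ points, and $\delta\ge cI$.

Put $k=2\delta$. A birational projection onto a hypersurface shows that the
Hilbert function of the image at $k$ is at least
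$\delta\binom{\delta+d}{d}$. So there are $R\ge cIk^d$ monomials $f_i$ of
bidegree $(k,k)$ that are linearly independent on $Y_s$. All of $I$, $k$, and
$R$ are at most $p^{Cm}$. By Lemma \ref{zero} there are $t_1,\dots,t_R$, with
$|t_j|_p\le p^{Cm}$, such that
$$\Delta=\det\bigl(f_i(x_{t_j},x_{t_j+s})\bigr)\ne0.$$

The varieties $B_t$ that occur are isogenous to $B$ by isogenies of degree at
most $p^{Cm}$. An isogeny changes the Faltings height by at most half the
logarithm of its degree, and the Weil height on $S$ is bounded linearly in
terms of the Faltings height (see \S\S3--4 of \cite{Faltings} and V.4 of
\cite{FC}). So the points $x_{t_j}$ and $x_{t_j+s}$ have absolute logarithmic
height at most $Cm$.

At each place, divide $|\Delta|$ by the product of the $k$-th powers of the
maximum norms of the $2R$ coordinate vectors. The quotient is at most $R!$ at
the infinite places and at most $1$ at the finite places. Lemma \ref{local}
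applies at all the places above $v$, whose total weight is
$[F_v:\Q_q]/[F:\Q]$. The product formula gives
$$cRk\,p^{\epsilon m/2d}\le CRkm+R\log R.$$
Thus $p^{\epsilon m/2d}\le Cm$, which is false for large $m$.
\end{proof}

\section{Centers}
\label{centers}

The first result extends the theorems of \cite{SZ}. It needs only Serre's
method of characteristic polynomials \cite{Serre}.

\begin{thm}\label{indep}
Suppose $A$ is an abelian variety over a finitely generated field $F$ of any
characteristic, and $D$ is the center of $\End^0(A)$. Then the $\Q$-torus
$D^\times$ has an algebraic subgroup $Z_A$ such that
$Z(G_\ell)=Z_A\times_\Q\Q_\ell$ for all $\ell\ne\mathrm{char}(F)$.
\end{thm}

\begin{proof}
By Theorem \ref{known}(i), $Z(G_\ell)$ is the intersection of $G_\ell$ with
the torus. Given two primes, enlarge $F$ so that both Galois images have
connected Zariski closure. Let $\chi$ send a $D$-linear automorphism of
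$V_\ell(A)$ to its $D$-linear characteristic polynomial, viewed in the
$\Q$-variety of monic polynomials with invertible constant term. If $T$ is a
maximal torus of $G_\ell$, then $\chi(G_\ell)=\chi(T)$, and this set is closed
since $\chi|_T$ is finite. By Chebotarev's theorem it is the Zariski closure
of the polynomials of the powers of Frobenius elements. These have
coefficients in $D$ and do not depend on $\ell$, because traces of
endomorphisms of the reductions are rational and do not depend on $\ell$.
Finally, a semisimple $D$-linear operator with the same polynomial as
$z\in(D\otimes\bar\Q_\ell)^\times$ is equal to $z$. So $z\in G_\ell$ if and
only if $\chi(z)\in\chi(G_\ell)$. This condition is defined over $\Q$ and is
the same for both primes.
\end{proof}

From now on $F\subset\C$, so that \eqref{main} reads $Z_A=Z(MT_A)$. The
quotient $Z(MT_A)/Z_A$ is a homomorphic image of the corresponding quotient
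for $A^+$. In studying it we may therefore replace $A$ by $A^+$. By Lemma
\ref{special} and Theorem \ref{indep} we may then specialize to a number
field. This preserves the factors $A_U$ and the multiplicities with which $E$
acts on their Lie algebras. The next two lemmas concern the resulting variety.

Choose $v$, $\pi$, and $T$ as in Theorem \ref{known}(iii). Let
$E_1\subset\C$ be a Galois CM field that contains $E$ and the eigenvalues of
$\pi$. Choose a prime $p$, prime to $v$, that splits completely in $E_1$, and
an embedding $j:\bar\Q\to\bar\Q_p$. Then $\g=\g_p$ and $\m\otimes\Q_p$ are
split. For admissible $U$ put $U_p=U\otimes_{E,j}\Q_p$. This is a summand of
$V_p(A)$, and by Theorem \ref{known} it is absolutely irreducible under $\g$.

\begin{lem}\label{simple}
For each simple ideal of $\m\otimes\Q_p$, exactly one simple ideal of $\g$ has
nonzero projection to it.
\end{lem}

\begin{proof}
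There is at least one, since the $U_p$ are irreducible. Let $L$ be the real
subfield of $E_1$, and $\p$ the prime of $L$ given by $j$. The given ideal is
$\h_\p$ for an absolutely simple ideal $\h$ of $\m\otimes L$. Suppose that two
distinct simple ideals $\s_1,\s_2$ of $\g$ project nontrivially to it. Let $N$
be the projection of a root vector of $\s_1$. Its Galois conjugates lie in the
projection of $\s_1$, so they commute with $\s_2$.

Let $\lambda$ be a coroot of $\s_2$ relative to $T$. Its differential
$d\lambda$ lies in $\Q[\pi]\otimes E_1$. The subgroup of $T$ that preserves a
polarization is compact over $\R$, and $\lambda$ takes values in it. So
complex conjugation on $E_1$ sends $d\lambda$ to $-d\lambda$. Multiplying
$d\lambda$ by a nonzero totally imaginary element of $E_1$ gives
$\xi\in\Q[\pi]\otimes L$, which acts on $V_p(A)$ as a nonzero element of
$\s_2$. By Theorem \ref{key} it commutes with $\h_\p$, so its projection to
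$\h_\p$ is zero. But this projection is injective on $\s_2$.
\end{proof}

\begin{lem}\label{distinct}
\begin{enumerate}
\item[(i)] For each $\sigma:E\to\C$ there is a semisimple
$\eta_\sigma\in\g$ that has, on every $U_p$, the same eigenvalues and
multiplicities as $\eta$ has on $U_\sigma$.
\item[(ii)] If $U$ and $U'$ are admissible and $U_p\cong U'_p$ as
$\g$-modules, then $U\cong U'$.
\end{enumerate}
\end{lem}

\begin{proof}
The Hodge--Tate decomposition at the place given by $j$ defines a cocharacter
of $G_p$ over $\C_p$ (see \cite{HT}). Its weights are $0$ and $1$, and the part
of weight $1$ is functorially a Tate twist of $\Lie(A)\otimes\C_p$. Conjugate
it to a cocharacter $\mu$ of $T$. On $U\otimes_{E,j\sigma}\Q_p$ the weight $1$
then has multiplicity $a_U(\sigma)\dim_EU$.

Let $Q_U\in E[X]$ be the $E$-linear characteristic polynomial of $\pi$ on
$V_p(A_U)$. A character of $T$ is determined by its value at $\pi$, and the
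weights of $T$ on $U\otimes_{E,j\sigma}\Q_p$ correspond to the roots of
$\sigma Q_U$. Extend $\sigma$ to an automorphism of $E_1$. Then
$\sigma^{-1}\mu$ has weights $0$ and $1$ on $U_p$, and the weight $1$ has
multiplicity $a_U(\sigma)\dim_EU$. Let $\eta_\sigma$ be the component of its
differential in $\g$. It acts on $U_p$ as the traceless part of that
differential, which gives (i).

In (ii), part (i) shows that $a_U=a_{U'}$. By Lemma \ref{aux} the center of
$\Lie(MT_A)$ acts on $U_p$ and $U'_p$ by the same scalars, and hence so does
the center of $\Lie(G_p)$. Thus $U_p\cong U'_p$ as $G_p$-modules. By Theorem
\ref{known} they are isomorphic as $MT_A$-modules.
\end{proof}

\begin{thm}\label{center}
Suppose $A$ is an abelian variety over a finitely generated field
$F\subset\C$. If $\m$ has no exceptional ideal, then
$$Z(G_\ell)=Z(MT_A)\times_\Q\Q_\ell$$
for every prime $\ell$. In general, $Z(MT_A)/Z_A$ is killed by the least
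common multiple of $2$ and the sizes of the exceptional ideals.
\end{thm}

\begin{proof}
Make the reductions above, and work over $\bar\Q_p$. Let $z$ be a central
element of the simply connected group with Lie algebra $\m$. By Theorem
\ref{known}(ii), the first assertion follows if the image of every such $z$ in
$GL(V)$ lies in $G_p$.

For a simple ideal $\s$ of $\g$, let $\mathcal A(\s)$ be the set of
admissible $U$ such that $\s$ acts nontrivially on $U_p$. By Lemma
\ref{simple} these sets partition the admissible modules. By Lemma
\ref{distinct}, the members of $\mathcal A(\s)$ give pairwise non-isomorphic
irreducible $\s$-modules. Whenever $\eta_\sigma$ has a nonzero component in
$\s$, which happens for some $\sigma$, that component has exactly two
eigenvalues on each of them. So Lemma \ref{list} applies.

We look for a central element $z_\s$ of the simply connected group of $\s$
that acts as $z$ on all members of $\mathcal A(\s)$. If one exists for every
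$\s$, then $\prod z_\s$ acts as $z$ on all admissible modules, hence on $V$,
and we are done.

Suppose first that all members of $\mathcal A(\s)$ are self-dual. Then $z$
acts on each by a sign. By Lemma \ref{list} there is one member, or else $\s$
is of type $D$ and there are two. Their central characters are distinct and of
order $2$, so every choice of signs is realized by some $z_\s$.

Suppose next that some $U\in\mathcal A(\s)$ is not self-dual, and let $\h$ be
the simple ideal of $\m\otimes\Q_p$ that acts on $U_p$. There are two cases.

If $\h=\mathfrak{sl}_n$, then $n\ge3$, and we may take $U$ to be the standard
module. By Lemma \ref{distinct}(ii), $U_p$ is not self-dual under $\s$. In
case (a) of Lemma \ref{list}, the projection $\s\to\h$ is an isomorphism.
Otherwise $U_p$ is an exterior power with $k\ne m/2$, or a half-spin module of
$D_{2e+1}$ with $e\ge2$. Lemma \ref{list} then determines the multiplicities
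of every $\eta_\sigma$ that is nonzero on $U_p$. By Lemma \ref{distinct}(i)
these are the signatures of the noncompact real forms, so $\h$ is exceptional.

In the other case, $\h$ is of type $D_n$ with $n\ge5$ odd, and $U$ is a
half-spin module, of dimension $2^{n-1}$. Again $U_p$ is not self-dual under
$\s$. Case (a) is impossible because $\dim\s\le\dim\h$. Case (b) is impossible
because $\binom mk>m$, while a prime power that divides $\binom mk$ is at most
$m$. So $U_p$ is a half-spin module of $\s$, and $\s\to\h$ is an isomorphism.

Whenever $\s\to\h$ is an isomorphism, we claim that every
$U'\in\mathcal A(\s)$ is a module over $\h$. By Lemma \ref{list}, the
$\s$-module $U'_p$ is isomorphic to $U''_p$, where $U''$ is $U$, $U^*$, or, in
case (b), $\bigwedge^kU$. In the last case each $\eta_\sigma$ acts on $U_p$
either as zero or with multiplicities $1$ and $n-1$. The same is then true of
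$\eta$ on $U_\sigma$. So $U''$ is admissible in all cases, and Lemma
\ref{distinct}(ii) gives $U'\cong U''$. This proves the claim, and we take for
$z_\s$ the component of $z$ belonging to $\h$.

Thus $z_\s$ exists, except possibly when $\mathcal A(\s)$ has members that are
not self-dual and all of these belong to exceptional ideals onto which $\s$
does not project. In that event $z^b$ acts trivially on all members of
$\mathcal A(\s)$, where $b$ is the least common multiple in the statement.
Both assertions follow.
\end{proof}

\begin{cor}
Suppose $A$ is an abelian variety over a finitely generated field
$F\subset\C$, and $A_\C$ has no simple factor of type IV of dimension $10$ or
more. Then \eqref{main} holds, and for every $\ell$,
$$\mu_A\cap G_\ell(\Q_\ell)=\mu_A\cap MT_A(\Q).$$
\end{cor}

\begin{proof}
By Lemma \ref{list}, the only admissible modules over an exceptional ideal are
the standard module and its dual. If there is such an ideal, then
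$V\otimes\C$ has an irreducible $\m$-submodule of dimension at least $10$ that
is not self-dual. It occurs, together with its dual, in the homology of a
simple factor of $A_\C$. That factor has dimension at least $10$. It is of
type IV, since in the other types the Rosati involution fixes the center and
all constituents are self-dual. So Theorem \ref{center} applies. The last
assertion follows because $\mu_A$ commutes with $MT_A$.
\end{proof}

We end by identifying what is needed to remove the hypothesis.

\begin{prop}\label{rest}
The following statements about the abelian varieties over finitely generated
subfields of $\C$ are equivalent.
\begin{enumerate}
\item[(i)] Equality \eqref{main} holds for all $A$ and $\ell$.
\item[(ii)] For all $A$ and $\ell$, the algebra $\g_\ell\otimes\bar\Q_\ell$
projects onto each exceptional simple ideal of $\m\otimes\bar\Q_\ell$.
\end{enumerate}
\end{prop}

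\begin{proof}
The proof of Theorem \ref{center} shows that (ii) implies (i). Suppose (ii)
fails for $A$, $\ell$, and an ideal of size $n$ with standard module $U$. Make
the reductions above, using this $\ell$ in Lemma \ref{special} and taking $v$
prime to $\ell$. A proper semisimple subalgebra of $\mathfrak{sl}_n$ has rank
less than $n-1$. The rank of the projection is the rank of the group generated
by the ratios of the roots of $Q_U$. So the projection of $\g$ to
$\mathfrak{sl}(U_p)$ is not onto either.

As we saw, $U_p$ is then an exterior power for $\mathfrak{sl}_m$ or a
half-spin module. Put $b=m$ or $b=4$, respectively. Then $b<n$, the function
$ba_U$ has integer values, and the center of the derived group of $G_p$ acts
on $U_p$ by $b$-th roots of unity. Write $ba_U$ as a sum of $b$ CM types of
$E$. Let $C_1,\dots,C_b$ be abelian varieties of these types, and put
$B=A\times\prod C_i$. On
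$$U^{\otimes b}\otimes H_1(C_1,\Q)^{-1}\otimes\dots\otimes H_1(C_b,\Q)^{-1},$$
with tensor products over $E$, the Hodge grading is given by $\eta$. So the
connected center of $MT_B$ acts trivially on this space. Hence $Z_B$ acts
trivially on its $j$-component. The center of $SL(U_p)$ does not, because
$b<n$. Therefore $Z_B\ne Z(MT_B)$.
\end{proof}

\end{document}
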